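\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\mathrm{i}}

\title{The Johnson-Lindenstrauss lemma characterizes\\ log-Hilbertian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Banach space in which any $n$ points can be mapped linearly, with distortion $O(1)$, into an $O(\log n)$-dimensional subspace of $X$. We prove that every $n$-dimensional subspace of $X$ has Euclidean distortion $2^{O(\alpha(n))}$, where $\alpha$ is the inverse Ackermann function. This improves the bound $2^{2^{O(\log^*n)}}$ of Johnson and Naor and matches their lower bound. We also identify the spaces in question: they are exactly those in which every $n$-dimensional subspace is the direct sum of an $O(1)$-Euclidean space and a space of dimension $O(\log n)$. In particular they are weak Hilbert spaces. We show by an example that not every weak Hilbert space has this property.
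\end{abstract}

\section{Introduction}

By the Johnson-Lindenstrauss lemma~\cite{JL84}, the distances among $n$ points of a Hilbert space are nearly preserved by some linear map of rank $O(\log n)$. Following Johnson and Naor~\cite{JN10}, we say that a real Banach space $X$ \emph{satisfies the J-L lemma}, with constants $K,D\ge1$, if for every $n\ge2$ and $x_1,\ldots,x_n\in X$ there is a linear map $L:X\to X$ of rank at most $K\log n$ such that
\begin{equation}\label{eq:JL}
\|x_i-x_j\|\le\|Lx_i-Lx_j\|\le D\|x_i-x_j\|\qquad(1\le i,j\le n).
\end{equation}
The lemma is a basic tool in geometry and in the design of algorithms, and its possible extensions to other norms have been studied at length; see the survey~\cite{Naor18}. It fails in $L_1$~\cite{CS02} and in every $L_p$ with $p\ne2$~\cite{LMN05}. For the nonlinear problem in $\ell_p$, $p>2$, see~\cite{NR26}.

For a finite dimensional space $E$ let $c_2(E)$ be its Banach-Mazur distance to Euclidean space, and put
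$$
\Delta_X(n)=\sup\{c_2(E):\ E\subseteq X,\ \dim E\le n\}.
$$
Johnson and Naor proved that the J-L lemma forces $\Delta_X(n)\le2^{2^{O(\log^*n)}}$. They also proved that the $2$-convexified Tsirelson space $T^{(2)}$ satisfies the J-L lemma, while $\Delta_{T^{(2)}}(n)\ge2^{\Omega(\alpha(n))}$ by a result of Bellenot~\cite{Bell84}. Here $\alpha$ is the inverse Ackermann function, which we normalize as follows. For $k\ge1$ let $g_0(k)=k+1$, and let $g_{j+1}(k)$ be the value at $k$ of the $k$-fold iterate of $g_j$. Set
$$
\alpha_j(n)=\min\{k\ge1:\ g_j(k)\ge n\},\qquad \alpha(n)=\min\{j\ge1:\ g_j(j)\ge n\}.
$$
Thus $\alpha_2$ grows like $\log$ and $\alpha_3$ like $\log^*$. An example without an unconditional basis was later found by Su\'arez de la Fuente~\cite{Sua19}, but to our knowledge the gap between the two bounds has not been narrowed. It is asked in~\cite[Section 4]{JN10} which of them is nearer the truth. The answer is that the lower bound is sharp, up to the constant in the exponent.

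\begin{thm}\label{thm:upper}
For every $K,D\ge1$ there is $c=c(K,D)$ such that if $X$ satisfies the J-L lemma with constants $K,D$, then for all $n\in\N$,
$$
\Delta_X(n)\le2^{c\,\alpha(n)}.
$$
\end{thm}

The proof also tells us which spaces satisfy the J-L lemma. As in~\cite{JN10}, call $X$ \emph{$h$-Hilbertian} if there is $M$ such that every finite dimensional $E\subseteq X$ splits as $E=F\oplus G$, where $\dim F\le Mh(\dim E)$, $c_2(G)\le M$, and the projection onto $G$ along $F$ has norm at most $M$.

\begin{thm}\label{thm:char}
The following properties of a Banach space $X$ are equivalent.
\begin{enumerate}
\item[(i)] $X$ satisfies the J-L lemma.
\item[(ii)] $X$ is $\log$-Hilbertian.
\item[(iii)] $X$ is $\alpha_j$-Hilbertian for every $j$.
\end{enumerate}
\end{thm}

The implication (ii)$\Rightarrow$(i) is from~\cite[Section 3]{JN10}. What is new is (i)$\Rightarrow$(iii).

The upper bound of~\cite{JN10} comes from a recursion that passes from dimension $n$ to dimension $O(\log n)$, and this can only lead to functions of $\log^*n$. We use such a recursion too, in a form that is valid in each subspace of $X$. The main point is a different one: a space of which $X$ contains very many separated copies must be $O(1)$-Euclidean (Proposition~\ref{prop:copies}). This rests on a central limit theorem for a copy chosen at random and observed through Gaussian noise. It follows that $X$ is asymptotically Hilbertian, with explicit bounds. We then climb the Ackermann hierarchy, losing a constant factor at each level. For spaces with an unconditional basis this kind of iteration goes back to Casazza, Johnson and Tzafriri~\cite{CJT84} and to Nielsen and Tomczak-Jaegermann~\cite{NT92}. Here martingales take the place of disjointly supported vectors.

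\medskip

If in the definition above the condition on $\dim F$ is replaced by $\dim G\ge\dim E/M$, one obtains one of the equivalent definitions of Pisier's weak Hilbert spaces (see~\cite[Chapter 12]{P89} and~\cite[Section 4]{JN10}). So a space that satisfies the J-L lemma is a weak Hilbert space. Whether every weak Hilbert space is $\log$-Hilbertian was left open in~\cite{JN10}. This is true in the presence of an unconditional basis~\cite{NT92}, but not in general.

\begin{thm}\label{thm:example}
There is a weak Hilbert space $X$ such that $\Delta_X(n)\ge(\log\log n)^{1/5}$ for infinitely many $n$. In particular, $X$ does not satisfy the J-L lemma and is not $\log$-Hilbertian.
\end{thm}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

In this section $X$ satisfies the J-L lemma with constants $K,D$. The letters $c,C$ denote positive constants that depend only on $K,D$ and may change from line to line, and ``large'' means larger than such a constant. We write $\exp_0(n)=n$ and $\exp_{h+1}(n)=2^{\exp_h(n)}$. A random object is \emph{simple} if it takes finitely many values.

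We use the following standard facts about a $d$-dimensional normed space $V$ (see~\cite{TJ89}). It has an Auerbach basis. Every subset of its unit ball has a $\delta$-net of size at most $(1+2/\delta)^d$. By John's theorem it has a Euclidean norm with $\|v\|\le|v|\le\sqrt d\|v\|$, and one may take $|v|^2=d\,\E f(v)^2$, where $f$ is a simple random element of the unit ball of $V^*$.

For a random vector $\xi$ put $\|\xi\|_2=(\E\|\xi\|^2)^{1/2}$. If $\xi$ is defined on a finite probability space, put
$$
\ell(\xi)=\Big\|\sum_\omega\sqrt{\Pr(\omega)}\,\gamma_\omega\,\xi(\omega)\Big\|_2,
$$
where the $\gamma_\omega$ are i.i.d.\ standard Gaussians. This is a norm in $\xi$. It is the $L_2$ norm of the centered Gaussian vector that has the same second moments as $\xi$. For a finite dimensional space $E$ let $\tau(E)$ be the least $A$ such that
\begin{equation}\label{eq:tau}
A^{-1}\|\xi\|_2\le\ell(\xi)\le A\|\xi\|_2
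\end{equation}
for all simple $E$-valued $\xi$. In other words, $\tau(E)$ is the larger of the Gaussian type $2$ and cotype $2$ constants of $E$. It suffices to check~\eqref{eq:tau} when $\xi$ is symmetric and $\|\xi\|\equiv1$: given nonzero $x_i$ with $\sum\|x_i\|^2=1$, take $\xi=\pm x_i/\|x_i\|$ with probability $\|x_i\|^2/2$ each. Kwapie\'n's theorem~\cite{Kw72} is the second inequality in
\begin{equation}\label{eq:kwapien}
\tau(E)\le c_2(E)\le\tau(E)^2.
\end{equation}
Let $\tau_Y(n)$ be the supremum of $\tau(E)$ over $E\subseteq Y$ with $\dim E\le n$. For the zero space we set $\tau=c_2=1$.

\subsection{Random dimension reduction}

We first replace~\eqref{eq:JL} by a random map that does not depend on the points.

\begin{lem}\label{lem:random}
Let $E\subseteq X$ have dimension at most $n$, where $n\ge2$. There is a simple random linear map $L:E\to X$ of rank at most $C\log n$ such that for every $x\in E$,
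$$
\Pr\big(\|x\|\le\|Lx\|\le C\|x\|\big)\ge1-n^{-5}\qquad\text{and}\qquad\E\|Lx\|^4\le C\|x\|^4.
$$
\end{lem}

\begin{proof}
We may assume that $n$ is large, since otherwise the inclusion map will do. Put $r=10K\log n$ and $\e=1/(20K)$.

On every normed space $V$ with $\dim V\le r$ there are $n^2$ functionals $f_l$ with
\begin{equation}\label{eq:polytope}
\frac\e2\|v\|\le\max_l|f_l(v)|\le\|v\|\qquad(v\in V).
\end{equation}
(Sharper statements of this kind are in~\cite{Bar14}.) Indeed, let $v$ be a unit vector with norming functional $f_v$. The set $\e f_v+(1-\e)\{f\in B_{V^*}:f(v)\ge0\}$ lies in $B_{V^*}$, so a uniformly random $f\in B_{V^*}$ satisfies $f(v)\ge\e$ with probability at least $\frac12(1-\e)^r\ge\frac1{2n}$. Take $n^2$ independent such functionals, and apply the union bound over an $\e/2$-net of the unit sphere, which has at most $n^C$ points.

Let $\mathcal N$ be an $\e/8$-net of the ball of radius $Dn$ in $E^*$. Let $\mathcal P$ be the set of seminorms $p=\max_{l\le n^2}|h_l|$ with $h_l\in\mathcal N$. Then $|\mathcal P|\le(Cn)^{n^3}$. Call a unit vector $x$ \emph{good for $p$} if $3\e/8\le p(x)\le D+1$.

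Let $S$ be a finite $\e/(8Dn)$-net of the unit sphere of $E$, and let $\nu$ be any probability measure on $S$. Draw $n^9$ independent points from $\nu$. Since $|\mathcal P|e^{-n^4}<1$, we can fix the sample so that the following holds for all $p\in\mathcal P$: if all the sample points are good for $p$, then the points that are good for $p$ have $\nu$-measure at least $1-n^{-5}$.

Apply~\eqref{eq:JL} to the sample, an Auerbach basis of $E$, and $0$. We get $L:E\to X$ of rank at most $r$ with $\|L\|\le Dn$. Apply~\eqref{eq:polytope} to $V=L(E)$ and approximate each $f_l\circ L$ from $\mathcal N$. This gives $p\in\mathcal P$ such that for all unit vectors $x$,
$$
\frac\e2\|Lx\|-\frac\e8\le p(x)\le\|Lx\|+\frac\e8.
$$
Hence the sample points are good for $p$, and every $x$ that is good for $p$ satisfies
\begin{equation}\label{eq:good}
\e/4\le\|Lx\|\le2(D+2)/\e.
\end{equation}
So~\eqref{eq:good} holds on a set of $\nu$-measure at least $1-n^{-5}$.

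As $\nu$ was arbitrary, the minimax theorem yields a simple random $L$, of rank at most $r$ and norm at most $Dn$, such that each $x\in S$ satisfies~\eqref{eq:good} with probability at least $1-n^{-5}$. By the choice of $S$, the map $8L/\e$ satisfies the first assertion for all $x\in E$. The second assertion follows because its norm never exceeds $Cn$.
\end{proof}

The next lemma is our version of the recursion of~\cite{JN10}. The right-hand side is not squared, and the same subspace $Y$ appears on both sides.

\begin{lem}\label{lem:recursion}
There is an integer $C_1=C_1(K,D)$ such that $\tau_Y(2^n)\le C_1\tau_Y(n)$ for every subspace $Y\subseteq X$ and every $n\in\N$.
\end{lem}

\begin{proof}
We shall prove that $\tau_Y(n)\le C\tau_Y(C\log^6n)$ for $n\ge2$. Two applications of this give the lemma for large $n$, and John's theorem covers the remaining $n$.

Let $\xi$ be a simple random vector with $\|\xi\|\equiv1$ in a subspace $E\subseteq Y$ of dimension at most $n$. Let $\hat\xi$ be uniformly distributed on a sample of $s$ independent copies of $\xi$. Let $L$ be as in Lemma~\ref{lem:random}, independent of the sample, and let $r=C\log n$ bound its rank. We compute $\ell(\cdot)$ for fixed $L$ and a fixed sample, and $\E$ averages over these.

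Give $L(E)$ a Euclidean norm with $\|v\|\le|v|\le\sqrt r\|v\|$. Let $\delta$ be the Hilbert-Schmidt distance between the second moment matrices of $L\xi$ and $L\hat\xi$. By independence and the fourth moment bound, $\E\delta^2\le Cr^2/s$. Each of the two matrices is dominated by the other plus $\delta I$, so $|\ell(L\xi)-\ell(L\hat\xi)|\le\sqrt{\delta r}$. Therefore
$$
\E\big(\ell(L\xi)-\ell(L\hat\xi)\big)^2\le\frac{Cr^2}{\sqrt s},\qquad\text{while}\qquad\E\,\ell(L\xi)^2\ge\frac1r\E\|L\xi\|^2\ge\frac1{2r}.
$$
For $s=\lceil C'r^6\rceil$, with $C'$ large, the quantities $\E\,\ell(L\xi)^2$ and $\E\,\ell(L\hat\xi)^2$ thus agree up to a factor of $4$. Since $\frac12\|x\|^2\le\E\|Lx\|^2\le C\|x\|^2$ for all $x\in E$, they are comparable to $\ell(\xi)^2$ and $\E\,\ell(\hat\xi)^2$, respectively. Finally, $\tau_Y(s)^{-1}\le\ell(\hat\xi)\le\tau_Y(s)$ for every sample.
\end{proof}

Since the range of $L$ lies in $X$, Lemma~\ref{lem:random} can be iterated.

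\begin{lem}\label{lem:functional}
Let $k$ be large, put $r=\log\log\log k$, and let $F\subseteq X$ have dimension at most $k$. There is a simple random functional $\phi\in F^*$ such that for every $x\in F$,
\begin{equation}\label{eq:functional}
\E\phi(x)^2\ge\frac cr\|x\|^2,\qquad\E\phi(x)^4\le C\|x\|^4,\qquad\Pr\big(|\phi(x)|>\|x\|\big)\le e^{-r}.
\end{equation}
\end{lem}

\begin{proof}
Let $C\ge1$ be the constant of Lemma~\ref{lem:random}, and put $n_1=\lceil k\rceil$ and $n_{i+1}=\lceil C\log n_i\rceil$. Apply that lemma to $F$ with $n=n_1$. Given the outcome $L_1$, apply it to $L_1F$ with $n=n_2$. Given $L_1$ and $L_2$, apply it to $L_2L_1F$ with $n=n_3$. The composition $L=L_3L_2L_1$ has rank at most $n_4=O(r)$ and satisfies $\E\|Lx\|^4\le C^3\|x\|^4$. Since $n_1,n_2,n_3\ge e^r$, we have $\|x\|\le\|Lx\|\le C^3\|x\|$ with probability at least $1-e^{-r}$. Given $L$, let $f$ be the random functional on $L(F)$ from John's theorem, and take $\phi=C^{-3}f\circ L$.
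\end{proof}

\subsection{A central limit theorem}

Under mild assumptions, most marginals of a high dimensional random vector are nearly Gaussian~\cite{Sud78,DF84}. We need a statement of this kind for an arbitrary bounded vector, in a random direction about which we know only a fourth moment bound. It becomes true after conditioning on noisy observations of the vector. The idea of conditioning on a random number of observations comes from the pinning lemma~\cite{Mon08,RT12} and its Gaussian form~\cite{Eld20,EM21}. The proof establishes an approximate Stein identity.

\begin{lem}\label{lem:clt}
Let $B,R,\Theta\ge1$, $\beta>0$ and $T\in\N$. Let $\zeta,\psi$ be simple random vectors in $\R^d$ with $|\zeta|\le1$ and $\E\langle\psi,v\rangle^4\le B^4|v|^4$ for all $v\in\R^d$. Let $Z_1,\ldots,Z_T$ be standard Gaussian vectors, and let $t$ be uniform on $\{0,\ldots,T-1\}$. Assume that all of these are independent, and put $y_s=\zeta+\beta Z_s$.

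Let $\sigma^2$ and $\chi$ be the conditional variance and the conditional characteristic function of $a=\langle\psi,\zeta\rangle$ given $(\psi,t,y_1,\ldots,y_t)$. Then
$\eta=\sup_{0\le\theta\le\Theta}\big||\chi(\theta)|^2-e^{-\theta^2\sigma^2}\big|$ satisfies
$$
\E\eta\le\frac{dB^2}{R^2}+\frac{8\Theta^2B^2}{\sqrt T}+2\Theta^3\beta^2B^3d^{3/4}e^{\Theta^2\beta^2R^2/2}.
$$
\end{lem}

\begin{proof}
Let $m_s$ and $A_s$ be the conditional mean and covariance of $\zeta$ given $y_1,\ldots,y_s$. Put $M_s=\langle\psi,m_s\rangle$ and $\sigma_s^2=\langle A_s\psi,\psi\rangle$. Fix $s<T$ and $\theta\in[0,\Theta]$. Let $w$ be a measurable complex function of $(\psi,y_1,\ldots,y_s)$ with $|w|\le\mathbf 1_{\{|\psi|\le R\}}$. We claim that
\begin{equation}\label{eq:stein}
\Big|\E\big[we^{\im\theta a}\big(a-M_{s+1}-\im\theta\sigma_{s+1}^2\big)\big]\Big|\le\e_1:=\Theta^2\beta^2B^3d^{3/4}e^{\Theta^2\beta^2R^2/2}.
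\end{equation}

Write $Z=Z_{s+1}$, let $\E_\psi$ denote integration in $\psi$ alone, and extend $\langle\cdot,\cdot\rangle$ bilinearly to $\mathbb C^d$. The vector
$$
V=\E_\psi\Big[w\,\exp\big(\im\theta\langle\psi,y_{s+1}\rangle+\theta^2\beta^2|\psi|^2/2\big)\,\psi\Big]
$$
is a bounded function of $y_1,\ldots,y_{s+1}$. Hence
\begin{equation}\label{eq:orth}
\E\langle V,\zeta-m_{s+1}\rangle=0.
\end{equation}
Define $\rho_\psi$ by
$$
\exp\big(\im\theta\beta\langle\psi,Z\rangle+\theta^2\beta^2|\psi|^2/2\big)=1+\im\theta\beta\langle\psi,Z\rangle+\rho_\psi(Z).
$$
The exponential in $V$ is $e^{\im\theta a}$ times this expression, so $V=V_0+V_1+V_2$ accordingly. We treat the three contributions to~\eqref{eq:orth} in turn.

The contribution of $V_0$ is $\E[we^{\im\theta a}(a-M_{s+1})]$.

For $V_1$, note that $Z$ is independent of $(\psi,\zeta,y_1,\ldots,y_s)$. By Bayes' formula, the observation $y_{s+1}$ reweights the conditional law of $\zeta$ by the factor $\exp(\beta^{-2}\langle\zeta,y_{s+1}\rangle-\beta^{-2}|\zeta|^2/2)$. So the derivative of $m_{s+1}$ with respect to $y_{s+1}$ is $\beta^{-2}A_{s+1}$. Gaussian integration by parts in $Z$ gives
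$$
\im\theta\beta\,\E\big[we^{\im\theta a}\langle\psi,Z\rangle(a-M_{s+1})\big]=-\im\theta\,\E\big[we^{\im\theta a}\sigma_{s+1}^2\big].
$$

For $V_2$, a direct computation shows that $\E_Z\,\rho_\psi(Z)\overline{\rho_{\psi'}(Z)}=e^u-1-u$, where $u=\theta^2\beta^2\langle\psi,\psi'\rangle$. Let $\psi'$ be an independent copy of $\psi$. Since $|e^u-1-u|\le u^2e^{|u|}$,
$$
\E|V_2|^2\le\Theta^4\beta^4e^{\Theta^2\beta^2R^2}\,\E|\langle\psi,\psi'\rangle|^3.
$$
Moreover $\E|\psi|^4\le d^2B^4$, so $\E|\langle\psi,\psi'\rangle|^3\le B^3\E|\psi'|^3\le B^6d^{3/2}$. Since $\E|\zeta-m_{s+1}|^2\le1$, the contribution of $V_2$ is at most $\e_1$ in absolute value. This proves~\eqref{eq:stein}.

Next we replace $s+1$ by $s$. The sequences $M_s$ and $Q_s=M_s^2+\sigma_s^2$ are the martingales of conditional expectations of $a$ and $a^2$ given $(\psi,y_1,\ldots,y_s)$, and $\E a^4\le B^4$. Orthogonality of the increments gives, for the random index $t$,
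$$
\E(M_{t+1}-M_t)^2\le B^2/T,\qquad\E(Q_{t+1}-Q_t)^2\le B^4/T.
$$
Hence $\E|\sigma_{t+1}^2-\sigma_t^2|\le3B^2/\sqrt T$. Put
$$
\kappa(\theta)=\E\big[e^{\im\theta a}(a-M_t-\im\theta\sigma_t^2)\,\big|\,\psi,t,y_1,\ldots,y_t\big].
$$
For each $s$ choose $w$ in~\eqref{eq:stein} so as to cancel the argument of $\kappa(\theta)$ on $\{t=s\}$, and average over $s$. We obtain
$$
\E\big[\mathbf 1_{\{|\psi|\le R\}}|\kappa(\theta)|\big]\le\e_1+4\Theta B^2/\sqrt T.
$$
Now $\chi'=(\im M_t-\theta\sigma^2)\chi+\im\kappa$, so $\big|(|\chi|^2)'+2\theta\sigma^2|\chi|^2\big|\le2|\kappa|$. As $\chi(0)=1$, it follows that $\eta\le2\int_0^\Theta|\kappa(\theta)|\,d\theta$. It remains to note that $\eta\le1$ and $\Pr(|\psi|>R)\le dB^2/R^2$.
\end{proof}

\subsection{Spaces that occur many times}

\begin{prop}\label{prop:copies}
There are integers $C_0,h_0$, depending only on $K,D$, with the following property. Let $E$ be an $m$-dimensional normed space and let $N\ge\exp_{h_0}(m)$. Suppose that $u_1,\ldots,u_N:E\to X$ are linear maps with
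$$
\|u_jx\|\le2\|x\|\qquad\text{and}\qquad\|u_jx-u_lx\|\ge\tfrac12\|x\|\qquad(x\in E,\ j\ne l).
$$
Then $c_2(E)\le C_0$.
\end{prop}

\begin{proof}
Put $k=2K\log N$ and $r=\log\log\log k$. By the choice of $h_0$ we may assume that $r$ is large and $r\ge m$.

\emph{Step 1: reduction to dimension $k$.} Apply~\eqref{eq:JL} to $0$ and the points $u_jx$, where $x$ runs over a $1/(32D)$-net of the unit sphere of $E$. There are at most $N^2$ such points. Replace $u_j$ by $Lu_j$. Now all the $u_j$ take values in a subspace $F\subseteq X$ with $\dim F\le k$, and by approximation from the net,
\begin{equation}\label{eq:separated}
\|u_jx\|\le4D\|x\|,\qquad\|u_jx-u_lx\|\ge\tfrac14\|x\|\qquad(x\in E,\ j\ne l).
\end{equation}

\emph{Step 2: a Hilbertian norm on $E$.} Let $\phi$ be as in Lemma~\ref{lem:functional}. Give $F$ the Euclidean norm $|z|=(\E\phi(z)^2)^{1/2}$, so that $c\|z\|/\sqrt r\le|z|\le C\|z\|$. Give $E$ a Euclidean norm with $\|x\|\le|x|\le\sqrt m\|x\|$. The operators from $E$ to $F$, with the Hilbert-Schmidt norm, form a Euclidean space $\R^d$ with $d\le kr$. In it $|u_j|\le\lambda:=C\sqrt m$ for all $j$.

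Let $J$ be uniform on $\{1,\ldots,N\}$ and put $\zeta=u_J/\lambda$. Set
$$
T=\lceil(\log k)^{1/3}\rceil,\qquad\beta^2=\frac{2T}{\log N}=\frac{4KT}k,
$$
and let $t$ and $y_s$ be as in Lemma~\ref{lem:clt}. Let $J'$ be a conditionally independent copy of $J$ given $(t,y_1,\ldots,y_t)$. Take $\phi$ independent of all of these, and define a Hilbertian seminorm on $E$ by
$$
H(x)^2=\E\,\phi(u_Jx-u_{J'}x)^2.
$$
We shall show that $c/r\le H(x)^2\le C/r$ whenever $\|x\|=1$, which proves the proposition.

\emph{Step 3: the lower bound.} Fix $t$. Let $\Lambda_j$ be the density of the law of $(y_1,\ldots,y_t)$ given $J=j$, with respect to the law of $(\beta Z_1,\ldots,\beta Z_t)$. Let $\E_0$ denote expectation under the latter. Then $\E_0\Lambda_j^2\le e^{T/\beta^2}=\sqrt N$. Writing $p_j$ for the conditional probability that $J=j$, we have
$$
\Pr(J=J')=\frac1N\E_0\sum_jp_j\Lambda_j\le\frac1N\Big(\sum_j\E_0\Lambda_j^2\Big)^{1/2}\le N^{-1/4}\le\frac12.
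$$
By~\eqref{eq:separated} and the first inequality in~\eqref{eq:functional}, $H(x)^2\ge c/r$.

\emph{Step 4: the upper bound.} Fix $x$ with $\|x\|=1$, and define $\psi\in\R^d$ by $\langle\psi,v\rangle=\lambda\phi(vx)$. Then $a=\langle\psi,\zeta\rangle=\phi(u_Jx)$ and, in the notation of Lemma~\ref{lem:clt}, $H(x)^2=2\E\sigma^2$. Also
$$
\E\langle\psi,v\rangle^4\le C\lambda^4\|vx\|^4\le Cm^4r^2|v|^4\le r^8|v|^4.
$$
Apply Lemma~\ref{lem:clt} with $B=r^2$, $\Theta=r$ and $R^2=k(\log k)^{1/3}$. Since $\Theta^2\beta^2R^2\le Cr^2(\log k)^{2/3}$, we get
$$
\E\eta\le r^5(\log k)^{-1/3}+8r^6(\log k)^{-1/6}+k^{-1/4+o(1)}\le\frac1{\log\log k}=e^{-r}.
$$
Put $b=4D$, and let $\delta$ be the conditional probability that $|a|>b$, given $(\psi,t,y_1,\ldots,y_t)$. By~\eqref{eq:functional} and~\eqref{eq:separated}, $\E\delta\le e^{-r}$ and $\E a^4\le C$. Let $n=\lfloor r/4\rfloor$, and let $\mathcal A$ be the event that $\eta+2\delta\le4^{-n}/16$. By Markov's inequality, $\Pr(\mathcal A^c)\le48e^{-r/2}$.

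We claim that $\sigma\le20b/\sqrt n$ on $\mathcal A$. Suppose not, and put $\theta=1/(\sigma\sqrt{2n})$, so that $(2b\theta)^2\le1/200$. Work conditionally, and let $a'$ be an independent copy of $a$. The characteristic function of $a-a'$ is $|\chi|^2$. The function $z\mapsto\sin^{2n}(\theta z)$ is a linear combination of cosines with frequencies in $[0,2n\theta]\subseteq[0,\Theta]$, and the absolute values of the coefficients add up to $1$. Hence, with $\gamma$ a standard Gaussian,
$$
\E\sin^{2n}(\gamma/\sqrt n)\le\eta+\E\sin^{2n}\big(\theta(a-a')\big)\le\eta+2\delta+200^{-n}<4^{-n}/8.
$$
On the other hand, restricting to $\sqrt n\le\gamma\le\sqrt n+1$ shows that the left-hand side is at least $(\sin1)^{2n}e^{-n-1}/\sqrt{2\pi}>4^{-n}/8$. This proves the claim. Consequently
$$
\E\sigma^2\le\frac{400b^2}n+\big(\E a^4\big)^{1/2}\,\Pr(\mathcal A^c)^{1/2}\le\frac Cr.\qedhere
$$
\end{proof}

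We deduce that $X$ is asymptotically Hilbertian. The selection of many copies of one bad subspace is modelled on Johnson's proof that weak Hilbert spaces have this property~\cite[Chapter 14]{P89}.

\begin{cor}\label{cor:asymptotic}
There is $h=h(K,D)$ such that for every $m\in\N$ some closed subspace $Y\subseteq X$ of codimension at most $\exp_h(m)$ satisfies $\Delta_Y(m)\le C_0$.
\end{cor}

\begin{proof}
The normed spaces of dimension at most $m$ can be divided into at most $\exp_{h'}(m)$ classes, with $h'$ universal, so that any two spaces in a class are $2$-isomorphic. To see this, use an Auerbach basis to write the norm so that $\|x\|_\infty\le\|x\|\le m\|x\|_\infty$. Then record the dimension, and the values of the norm up to $1/100$ on a fixed $1/(100m)$-net of the $\ell_\infty$ sphere.

Put $N=\exp_{h_0}(m)$ and $N'=N\exp_{h'}(m)$. Suppose that every closed subspace $Y$ of codimension at most $5^mN'$ has $\Delta_Y(m)>C_0$. Choose successively $E_1,\ldots,E_{N'}\subseteq X$ with $\dim E_j\le m$ and $c_2(E_j)>C_0$, as follows. After choosing $E_l$, pick at most $5^m$ norm one functionals $f\in X^*$ such that $\max|f(x)|\ge\|x\|/2$ on $E_l$, and choose all later spaces in their common kernel. Then $\|x-x'\|\ge\|x\|/2$ whenever $x\in E_l$, $x'\in E_j$ and $l<j$.

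Some $N$ of these spaces lie in one class. Let $E$ be one of them, and map it onto each of them by an operator $u$ with $\|x\|\le\|ux\|\le2\|x\|$. Proposition~\ref{prop:copies} gives $c_2(E)\le C_0$, a contradiction.
\end{proof}

\subsection{The iteration}

By Corollary~\ref{cor:asymptotic} there is $h_1=h_1(K,D)$ such that, with $\Psi=\exp_{h_1}$, for every $k\in\N$ we can fix a closed subspace $Y_k\subseteq X$ with
\begin{equation}\label{eq:Yk}
\dim(X/Y_k)\le\Psi(k),\qquad\Delta_{Y_k}(2b^k)\le C_0,\quad\text{where }b=64C_0^4k.
\end{equation}
In $Y_k$, martingales of length $k$ behave as they do in Hilbert space.

\begin{lem}\label{lem:martingale}
Let $0=\xi_0,\xi_1,\ldots,\xi_k$ be a $Y_k$-valued martingale on a finite probability space. Put $d_i=\xi_i-\xi_{i-1}$, $S^2=\sum_i\|d_i\|_2^2$ and $S_\ell^2=\sum_i\ell(d_i)^2$. Then
$$
\frac S{2C_0}\le\|\xi_k\|_2\le2C_0S,\qquad\frac{S_\ell}{C_0}\le\ell(\xi_k)\le C_0S_\ell.
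$$
\end{lem}

\begin{proof}
The $d_i$ are uncorrelated, so the Gaussian vector associated with $\xi_k$ is a sum of $k$ independent Gaussian vectors associated with the $d_i$. Insert independent signs in this sum, condition on the vectors, and use $\Delta_{Y_k}(k)\le C_0$. This gives the second assertion.

For the first, let $(\F_i)$ be the filtration, with $\F_0$ trivial. Label the complete $b$-ary tree of depth $k$ at random. The root is labelled by the whole space. If a vertex is labelled by an atom of $\F_{i-1}$, its children receive independent atoms of $\F_i$, drawn from the conditional distribution given that atom. Each vertex of depth $i$ thus carries a value of $d_i$. Along an independent uniformly random branch these values have the law of $(d_1,\ldots,d_k)$, and we denote them by the same letters.

Let $\bar d_i$ be the average of the values at the $b$ children of the vertex of depth $i-1$ on the branch. Conditionally it is an average of $b$ independent mean zero vectors, so symmetrization gives $\|\bar d_i\|_2\le2C_0b^{-1/2}\|d_i\|_2$. Therefore
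\begin{equation}\label{eq:drift}
\sum_i\|\bar d_i\|_2\le2C_0\sqrt{k/b}\,S=\frac S{4C_0}.
\end{equation}
Given the labels, the $d_i-\bar d_i$ are martingale differences in a subspace of $Y_k$ of dimension at most $2b^k$. By~\eqref{eq:Yk}, $\|\sum_i(d_i-\bar d_i)\|_2$ is within a factor $C_0$ of $(\sum_i\|d_i-\bar d_i\|_2^2)^{1/2}$. By~\eqref{eq:drift} the latter lies between $3S/4$ and $5S/4$. One more use of~\eqref{eq:drift} completes the proof.
\end{proof}

\begin{prop}\label{prop:hierarchy}
There is an integer $A=A(K,D)\ge2$ such that for all $j\ge0$ and $k\ge A^{j+1}$,
$$
\tau_{Y_k}(g_j(k))\le A^{j+1}.
$$
\end{prop}

\begin{proof}
Choose $h_2=h_2(K,D)$ so that $\prod_{l=1}^n(9l^2\Psi(l)^2)^{\Psi(l)}\le\exp_{h_2}(n)$ for all $n$, and put $A=16C_0^2C_1^{h_2}$. The case $j=0$ follows from~\eqref{eq:Yk}. Assume the assertion for $j$, and let $k\ge A^{j+2}$.

Put $k_0=k$ and $k_{i+1}=g_j(k_i)$, so that $k_k=g_{j+1}(k)$. By the induction hypothesis and Lemma~\ref{lem:recursion},
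\begin{equation}\label{eq:induction}
\tau_{Y_{k_i}}\big(\exp_{h_2}(k_{i+1})\big)\le B:=C_1^{h_2}A^{j+1}\qquad(0\le i<k).
\end{equation}
Note that $B+1\le k$. Let $\xi$ be a symmetric random vector on a finite probability space, with $\|\xi\|\equiv1$ and with values in a subspace of $Y_k$ of dimension at most $k_k$.

For $0\le i<k$ let $P_i$ be a projection on $X$ with kernel $Y_{k_i}$ and $\|P_i\|\le2\Psi(k_i)$. One is obtained by lifting an Auerbach basis of $X/Y_{k_i}$. Its rank is at most $\Psi(k_i)$. So we can partition the probability space into at most $(9k^2\Psi(k_i)^2)^{\Psi(k_i)}$ sets, on each of which the values of $P_i\xi$ have diameter at most $1/(k^2\Psi(k_i))$. Since $P_0\xi=0$, we take the trivial partition for $i=0$. Let $\F_i$ be generated by the partitions with indices $0,\ldots,i$. It has at most $\exp_{h_2}(k_i)$ atoms. Let $\F_k$ be the full $\sigma$-algebra. The martingale $\xi_i=\E[\xi\,|\,\F_i]$ takes values in $Y_k$, starts at $0$ and ends at $\xi$.

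Fix $0\le i<k$, and put $d=\xi_{i+1}-\xi_i$ and $e=P_id$. Both $P_i\xi_{i+1}$ and $P_i\xi_i$ are averages of values of $P_i\xi$ on the same atom of $\F_i$. Hence $\|e\|\le1/(k^2\Psi(k_i))$ pointwise. By John's theorem in the range of $P_i$, both $\|e\|_2$ and $\ell(e)$ are at most $k^{-2}$.

The vector $d-e$ takes values in $Y_{k_i}$, and they span a space of dimension at most $\exp_{h_2}(k_{i+1})$. For $i+1<k$ this is because $d-e$ is $\F_{i+1}$-measurable, and for $i+1=k$ it follows from the assumption on $\xi$. So~\eqref{eq:induction} applies to $d-e$. As $(B+1)k^{-2}\le1/k$, we obtain
$$
\ell(d)\le B\|d\|_2+1/k,\qquad\|d\|_2\le B\ell(d)+1/k.
$$
In the notation of Lemma~\ref{lem:martingale}, $S_\ell\le BS+k^{-1/2}$ and $S\le BS_\ell+k^{-1/2}$. Since $\|\xi\|_2=1$ and $k\ge16C_0^2$, that lemma gives
$$
\ell(\xi)\le C_0(2C_0B+1),\qquad1\le2C_0^2B\,\ell(\xi)+\tfrac12.
$$
Thus $\tau_{Y_k}(g_{j+1}(k))\le4C_0^2B\le A^{j+2}$.
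\end{proof}

To pass from $Y_k$ to $X$ we need an elementary lemma.

\begin{lem}\label{lem:split}
Let $E$ be a finite dimensional normed space, and let $G_0\subseteq E$ have codimension at most $q$ and $c_2(G_0)\le B$. Then $E=F\oplus G$, where $\dim F\le5^q$, $G\subseteq G_0$, and the projection onto $G$ along $F$ has norm at most $3B$.
\end{lem}

\begin{proof}
Lift a $1/2$-net of the unit sphere of $E/G_0$ to unit vectors of $E$, and let $F$ be their span. By successive approximation, every $x\in E$ can be written as $w+y$ with $w\in F$, $y\in G_0$ and $\|w\|\le2\|x\|$. Then $\|y\|\le3\|x\|$. Let $G$ be the orthogonal complement of $F\cap G_0$ in $G_0$, for a Euclidean norm that realizes $c_2(G_0)$. Then $E=F\oplus G$, and the component of $x$ in $G$ is the orthogonal projection of $y$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:upper}. Let $E\subseteq X$ have dimension at most $n$, and put $j=\alpha(n)$ and $k=A^{j+1}$. Then $n\le g_j(j)\le g_j(k)$. By Proposition~\ref{prop:hierarchy} and~\eqref{eq:kwapien}, the space $G_0=E\cap Y_k$ satisfies $c_2(G_0)\le k^2$, and its codimension in $E$ is at most $\Psi(k)$. Split $E=F\oplus G$ by Lemma~\ref{lem:split}. A bounded number of applications of Lemma~\ref{lem:recursion}, followed by John's theorem, gives
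$$
c_2(F)\le\tau_X\big(5^{\Psi(k)}\big)^2\le C\tau_X(k)^2\le Ck.
$$
Since $c_2(G)\le k^2$ and the projection onto $G$ has norm at most $3k^2$, we conclude that
$$
c_2(E)\le Ck^4=CA^{4\alpha(n)+4}.\eqno{\qed}
$$

\section{Proof of Theorem~\ref{thm:char}}

Since $g_2(k)=2^kk$, (iii) implies (ii). As already mentioned, (ii) implies (i) by~\cite[Section 3]{JN10}: one applies the Euclidean J-L lemma to the summand $G$ and leaves $F$ alone.

Assume (i). As $\alpha_{j+1}\le\alpha_j$, it suffices to prove (iii) for a fixed $j\ge3$. Let $E\subseteq X$ have dimension $n$. We may assume that $n$ is large in terms of $j,K,D$, since otherwise we take $F=E$. Let $k$ be the largest integer with $5^{\Psi(k)}\le\alpha_j(n)$. Then $k$ is large too, and in particular $k\ge A^{j+2}$. Since $g_j(k)\ge g_3(k)\ge\exp_k(k)$, we have $\alpha_j(n)<5^{\Psi(k+1)}\le g_j(k)$. Therefore
$$
n\le g_j(\alpha_j(n))\le g_j(g_j(k))\le g_{j+1}(k).
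$$
Proposition~\ref{prop:hierarchy} gives $c_2(E\cap Y_k)\le A^{2j+4}$. Lemma~\ref{lem:split} now provides the required decomposition, with $\dim F\le5^{\Psi(k)}\le\alpha_j(n)$.\qed

\section{Proof of Theorem~\ref{thm:example}}

In this section all constants are universal. We shall glue Euclidean spaces of rapidly increasing dimensions along a conditional basis of Hilbert space. The gluing maps are nearly linear on subspaces of small dimension. They use logarithmic weights, in the manner of Kalton and Peck~\cite{KP79}.

For a finitely supported real sequence $a$ put
$$
H(a)^2=c_0\int_{-\pi}^\pi\Big|\sum_ja_je^{\im j\theta}\Big|^2|\theta|^{-1/2}\,d\theta,
$$
where $c_0$ is chosen so that the unit vectors have norm $1$. By a theorem of Babenko~\cite{Bab48}, the coordinate projections onto intervals of indices are uniformly bounded for this Hilbertian norm. On $\R^m$ we have $H(a)\le\sqrt m|a|$. Integrating over $|\theta|\le1/m$ gives $H(1,\ldots,1)\ge cm^{3/4}$.

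Let $m$ be large. Put $n_i=2^{m^{i+1}}$ for $0\le i\le m$ and $N=n_m$. For $1\le i\le m$ put $k_i=n_{i-1}^2=n_i^{2/m}$ and $G_i=\R^{n_i}$. Since $\log N\le m^{m+1}$ is much smaller than $n_1^{1/3}$, a random choice of signs gives unit vectors $v_{i,1},\ldots,v_{i,N}\in G_i$ with $|\langle v_{i,s},v_{i,t}\rangle|\le n_i^{-1/3}$ for $s\ne t$. Let $\omega_i(u)=\max\{0,1+10\log u/\log n_i\}$ for $0<u\le1$, and $\omega_i(0)=0$. Define a homogeneous map $\Omega_i:G_i\to\R^N$ by $\Omega_i(0)=0$ and
$$
\Omega_i(x)_t=\langle x,v_{i,t}\rangle\,\omega_i\big(|\langle x,v_{i,t}\rangle|/|x|\big).
$$

\begin{lem}\label{lem:linear}
We have $|\Omega_i(x)|\le\sqrt2|x|$ for $x\in G_i$. If $F\subseteq G_i$ and $\dim F\le k_i$, then there is a linear map $\Lambda:F\to\R^N$ with $|\Omega_i(x)-\Lambda x|\le\frac{40}m|x|$ for all $x\in F$.
\end{lem}

\begin{proof}
We drop the index $i$. Let $w_t$ be the length of the orthogonal projection of $v_t$ onto $F$, and let $S=\{t:w_t>n^{-1/10}\}$. The Gram matrix of any $n^{1/3}$ or fewer of the $v_t$ has norm at most $2$. So if $S'\subseteq S$ and $|S'|\le n^{1/3}$, then $|S'|n^{-1/5}\le\sum_{t\in S'}w_t^2\le2k$, whence $|S'|\le2n^{3/10}<\lfloor n^{1/3}\rfloor$. It follows that $|S|\le n^{1/3}$.

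Let $x\in F$ be a unit vector and put $a_t=|\langle x,v_t\rangle|$, so that $a_t\le w_t$. Then $\Omega(x)$ is supported on $S$, and
$$
\sum_{t\in S}a_t^2\le2,\qquad\sum_{t\in S}w_t^2\le2k.
$$
This proves the first assertion. Define $(\Lambda x)_t=\langle x,v_t\rangle\omega(w_t)$. Then
$$
|\Omega(x)-\Lambda x|^2\le\frac{100}{\log^2n}\sum_{t\in S}a_t^2\log^2(w_t/a_t).
$$
The terms with $w_t/a_t\le k$ add up to at most $2\log^2k$. Each of the others is at most $w_t^2k^{-2}\log^2k$, because $u^{-1}\log u$ decreases for $u\ge e$. So the sum is at most $4\log^2k$. Finally, $\log k/\log n=2/m$.
\end{proof}

For $x=(x_1,\ldots,x_m)$ in $E_m=G_1\oplus\cdots\oplus G_m$ put $|x|^2=\sum_i|x_i|^2$ and
$$
q(x)^2=|x|^2+\sum_{t=1}^NH\big(\Omega_1(x_1)_t,\ldots,\Omega_m(x_m)_t\big)^2.
$$
The function $q$ has the following properties.
\begin{enumerate}
\item[(a)] $|x|\le q(x)\le2\sqrt m|x|$ on $E_m$, and $q(x)\le2|x|$ on each $G_i$.
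\item[(b)] $q(Px)\le Cq(x)$ if $P$ is the natural projection onto $G_j\oplus\cdots\oplus G_m$.
\item[(c)] If $F\subseteq G_j\oplus\cdots\oplus G_m$ and $\dim F\le k_j$, then there is a Hilbertian norm $q_0$ on $F$ with $\frac12q_0\le q\le\frac32q_0$.
\end{enumerate}
Property (a) follows from Lemma~\ref{lem:linear}, and (b) from Babenko's theorem. For (c), apply Lemma~\ref{lem:linear} to the projection of $F$ to each $G_i$, $i\ge j$, and define $q_0$ by replacing each $\Omega_i$ with its linear approximation. Then $|q(x)-q_0(x)|\le\sqrt m\cdot\frac{40}m|x|\le\frac12q_0(x)$.

Give $E_m$ the largest norm $\|\cdot\|$ that is dominated by $q$. We claim that $q\le9\|\cdot\|$. If $\|x\|<1$, then $x$ is a convex combination of points of $\{q\le1\}$. By random sampling there is an average $\bar x$ of $m$ such points with $|x-\bar x|\le m^{-1/2}$. Apply (c), with $j=1$, to the span of these points and $x$. Then $q_0(\bar x)\le2$ and $q_0(x-\bar x)\le2q(x-\bar x)\le4$, so $q(x)\le9$ as claimed.

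Next we bound $c_2(E_m)$ from below. Let $\xi=(v_{1,t},\ldots,v_{m,t})$, with $t$ uniform on $\{1,\ldots,N\}$. Since $\Omega_i(v_{i,t})_t=1$, we have $\|\xi\|\ge H(1,\ldots,1)/9\ge cm^{3/4}$. Let $\Gamma=(\Gamma_1,\ldots,\Gamma_m)$ be the centered Gaussian vector with the same second moments as $\xi$. Then $\E|\Gamma|^2=m$, and $\E\langle\Gamma_i,v_{i,t}\rangle^2\le2n_i^{-2/3}$ for every $t$. Now $\Omega_i(x)=0$ unless $|x|\le n_i^{1/10}\max_t|\langle x,v_{i,t}\rangle|$. Hence
$$
\E|\Omega_i(\Gamma_i)|^2\le2n_i^{1/5}\,\E\max_t\langle\Gamma_i,v_{i,t}\rangle^2\le Cn_i^{-7/15}\log N\le\frac1m.
$$
It follows that $\ell(\xi)^2\le\E q(\Gamma)^2\le2m$. As $\dim E_m\le2N$, for large $m$ we get
\begin{equation}\label{eq:far}
c_2(E_m)\ge\tau(E_m)\ge cm^{1/4}\ge(\log\log\dim E_m)^{1/5}.
\end{equation}

Choose large $m_1<m_2<\cdots$ with $2^{m_{l+1}}\ge\dim E_{m_1}+\cdots+\dim E_{m_l}$, and let $X$ be the $\ell_2$-sum of the spaces $E_{m_l}$. In view of~\eqref{eq:far} and Theorems~\ref{thm:upper} and~\ref{thm:char}, it remains to show that $X$ is a weak Hilbert space.

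List the summands $G_i$ of all the $E_{m_l}$, in their natural order, as $W_1,W_2,\ldots$, and let $\kappa_1<\kappa_2<\cdots$ be the corresponding numbers $k_i$. By construction, $\sum_{s<p}\dim W_s\le\kappa_p/2$. Let $P_p$ be the natural projection onto the closed span of $W_p,W_{p+1},\ldots$. By (b), $\|P_p\|\le C$. By (c), applied in each $E_{m_l}$, every subspace of $P_pX$ of dimension at most $\kappa_p$ has Euclidean distortion at most $C$.

Let $E\subseteq X$ have dimension $k$. Let $p$ be the largest index with $\kappa_p\le k$, or $p=1$ if there is none. Then $P_pE\subseteq W_p\oplus P_{p+1}E$ and $k<\kappa_{p+1}$. Together with (a), this gives $c_2(P_pE)\le C$. The space $G=E\cap P_pX$ is contained in $P_pE$ and has dimension at least $k/2$. Following $P_p$ by an orthogonal projection of $P_pE$ onto $G$, we obtain a projection of $E$ onto $G$ of norm at most $C$.\qed

\section{Remarks and open problems}

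We close with some consequences of the results above, and with two questions that they leave open.

\begin{enumerate}
\item By Theorem~\ref{thm:char}, the J-L lemma passes to subspaces. This is not clear from the definition, since the range of $L$ must then lie in the subspace. It also passes to the dual. Indeed, an $n$-dimensional $V\subseteq X^*$ embeds with distortion $3$ into $E^*$ for some $E\subseteq X$ with $\dim E\le5^n$. Since $X$ is $\alpha_3$-Hilbertian, $V$ has an $O(1)$-Euclidean subspace of codimension $O(\log^*n)$. By Lemma~\ref{lem:split}, $X^*$ is $\log$-Hilbertian.

\item Johnson and Naor asked whether there is $f(n)\uparrow\infty$ such that $\Delta_X(n)=O(f(n))$ implies the J-L lemma. There is not. Given $f$, choose for each $j\ge2$ an integer $n_j>j^2$ such that $f(n)\ge j$ for $n\ge n_j^{1/\log_2j}$. Define $p_j>2$ by $n_j^{1/2-1/p_j}=j$. Let $X$ be the $\ell_2$-sum of the spaces $\ell_{p_j}^{n_j}$, each repeated infinitely often. Lewis~\cite{Lew78} proved that $c_2(E)\le(\dim E)^{|1/2-1/p|}$ for $E\subseteq L_p$, and this gives $\Delta_X(n)\le\max\{2,f(n)\}$. Since $c_2(\ell_{p_j}^{n_j})=j$, Proposition~\ref{prop:copies} shows that $X$ fails the J-L lemma.

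\item Apply Proposition~\ref{prop:copies} to disjoint shifts of the span of the first $m$ vectors of a symmetric basis. It shows that a space with a symmetric basis that satisfies the J-L lemma is isomorphic to $\ell_2$. This covers the Orlicz sequence spaces that were suggested in~\cite{JN10} as possible examples.

\item Suppose that $L$ in~\eqref{eq:JL} may map into an arbitrary normed space of dimension at most $K\log n$. The proofs of Lemmas~\ref{lem:random} and~\ref{lem:recursion} are unaffected, so $\Delta_X(n)\le2^{O(\log^*n)}$. The estimate obtained for such spaces in~\cite[Section 4]{JN10} is $O(\log n)$. Lemma~\ref{lem:functional} and Proposition~\ref{prop:copies} do use that the range lies in $X$. Is $2^{O(\log^*n)}$ the right bound for arbitrary targets?

\item Every weak Hilbert space satisfies $\Delta_X(n)=O(\log n)$~\cite{P89}. Theorem~\ref{thm:example} shows that a power of $\log\log n$ can occur. We do not know the true maximal rate. Nor do we settle the further question from~\cite{JN10} of whether every weak Hilbert space is $h$-Hilbertian for some $h(n)=o(n)$.
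\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Bab48} K.~I. Babenko. On conjugate functions. {\em Dokl. Akad. Nauk SSSR}, 62:157--160, 1948.

\bibitem{Bar14} A.~Barvinok. Thrifty approximations of convex bodies by polytopes. {\em Int. Math. Res. Not.}, 2014(16):4341--4356, 2014.

\bibitem{Bell84} S.~F. Bellenot. The Banach space $T$ and the fast growing hierarchy from logic. {\em Israel J. Math.}, 47:305--313, 1984.

\bibitem{CJT84} P.~G. Casazza, W.~B. Johnson, and L.~Tzafriri. On Tsirelson's space. {\em Israel J. Math.}, 47:81--98, 1984.

\bibitem{CS02} M.~Charikar and A.~Sahai. Dimension reduction in the $\ell_1$ norm. In {\em 43rd IEEE Symposium on Foundations of Computer Science}, 2002.

\bibitem{DF84} P.~Diaconis and D.~Freedman. Asymptotics of graphical projection pursuit. {\em Ann. Statist.}, 12:793--815, 1984.

\bibitem{EM21} A.~El Alaoui and A.~Montanari. An information-theoretic view of stochastic localization. arXiv:2109.00709, 2021.

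\bibitem{Eld20} R.~Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. {\em Probab. Theory Related Fields}, 176:737--755, 2020.

\bibitem{JL84} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\em Contemp. Math.}, 26:189--206, 1984.

\bibitem{JN10} W.~B. Johnson and A.~Naor. The Johnson-Lindenstrauss lemma almost characterizes Hilbert space, but not quite. {\em Discrete Comput. Geom.}, 43:542--553, 2010. arXiv:0807.1919.

\bibitem{KP79} N.~J. Kalton and N.~T. Peck. Twisted sums of sequence spaces and the three space problem. {\em Trans. Amer. Math. Soc.}, 255:1--30, 1979.

\bibitem{Kw72} S.~Kwapie\'n. Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients. {\em Studia Math.}, 44:583--595, 1972.

\bibitem{LMN05} J.~R. Lee, M.~Mendel, and A.~Naor. Metric structures in $L_1$: dimension, snowflakes, and average distortion. {\em European J. Combin.}, 26:1180--1190, 2005.

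\bibitem{Lew78} D.~R. Lewis. Finite dimensional subspaces of $L_p$. {\em Studia Math.}, 63:207--212, 1978.

\bibitem{Mon08} A.~Montanari. Estimating random variables from random sparse observations. {\em European Trans. Telecommun.}, 19:385--403, 2008.

\bibitem{Naor18} A.~Naor. Metric dimension reduction: a snapshot of the Ribe program. In {\em Proceedings of the ICM}, 2018. arXiv:1809.02376.

\bibitem{NR26} A.~Naor and K.~Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079, 2026.

\bibitem{NT92} N.~J. Nielsen and N.~Tomczak-Jaegermann. Banach lattices with property (H) and weak Hilbert spaces. {\em Illinois J. Math.}, 36:345--371, 1992.

\bibitem{P89} G.~Pisier. {\em The volume of convex bodies and Banach space geometry}. Cambridge University Press, 1989.

\bibitem{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In {\em 23rd ACM-SIAM Symposium on Discrete Algorithms}, 2012.

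\bibitem{Sua19} J.~Su\'arez de la Fuente. A space with no unconditional basis that satisfies the Johnson-Lindenstrauss lemma. {\em Results Math.}, 74, 2019.

\bibitem{Sud78} V.~N. Sudakov. Typical distributions of linear functionals in finite-dimensional spaces of high dimension. {\em Soviet Math. Dokl.}, 19:1578--1582, 1978.

\bibitem{TJ89} N.~Tomczak-Jaegermann. {\em Banach-Mazur distances and finite-dimensional operator ideals}. Longman, 1989.

\end{thebibliography}

\end{document}
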